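\documentclass{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjec}[thm]{Conjecture}
\newtheorem{question}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\TT}{\mathbb T}

\begin{document}

\title[Lens spaces and Rudyak's conjecture]{The LS-category of products of lens spaces and the failure of Rudyak's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Lusternik--Schnirelmann category of the product of any two lens spaces. For $m\le n$ the number $\cat(L^m_p\times L^n_q)$ equals $n+1$ if $p$ and $q$ are relatively prime, and $m+n$ otherwise. Thus the counterexample to Rudyak's conjecture on degree one maps that Dranishnikov sought among these products does not exist.

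We show that the conjecture is nevertheless false. It fails in every dimension $n\ge5$, and for simply connected manifolds it fails exactly in the dimensions $n\ge 9$. Moreover, manifolds of category at most three admit degree one maps onto manifolds of arbitrarily large category.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a question of Rudyak~\cite{R1}, \cite[Open Problem 2.48]{CLOT}, which is usually quoted as follows.

\begin{conjec}\label{conj}
If $f:M\to N$ is a map of degree one between closed oriented manifolds, then $\cat M\ge\cat N$.
\end{conjec}

Rudyak proved this in dimensions $\le4$~\cite{R2}. It also holds for the collapse $M\#N\to N$~\cite{DSa}, and for normal maps onto an $(r-1)$-connected manifold $N$ with $\dim N\le 2r\cat N-3$~\cite{DSc}. The latter result extends Rudyak's theorem on stably parallelizable manifolds~\cite{R1}. For simply connected manifolds, Dranishnikov and Kundu~\cite{DK} proved the conjecture in dimensions $\le 6$, and in dimensions $7$ and $8$ under a spin hypothesis.

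Dranishnikov~\cite{D1} observed that for relatively prime $p$ and $q$ the product of lens spaces $L^n_p\times L^n_q$ receives a degree one map from a manifold of category $n+1$. This led him to the following problem.

\begin{question}\label{qu}
Can $\cat(L^n_p\times L^n_q)$ exceed $n+1$ when $p$ and $q$ are relatively prime?
\end{question}

The main theorem of~\cite{D1} gives the value $n+1$ for distinct primes $p,q>n/2$. For general odd relatively prime $p$ and $q$, the upper bound obtained there is $2n-2$. We remove all restrictions.

\begin{thm}\label{A}
For all odd $m,n$ with $3\le m\le n$, all $p,q\ge 2$, and all lens spaces $L^m_p$ and $L^n_q$,
$$
\cat(L^m_p\times L^n_q)=\begin{cases} n+1&\text{if }\gcd(p,q)=1,\\ m+n&\text{otherwise.}\end{cases}
$$
\end{thm}

So the answer to Problem~\ref{qu} is negative. In the rest of the paper we settle the conjecture itself.

\begin{thm}\label{B}
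For every $n\ge5$ there is a degree one map $M\to N$ of closed $n$-manifolds with $\cat M\le n-2$ and $\cat N\ge n-1$.
\end{thm}

In view of~\cite{R2}, Conjecture~\ref{conj} is true in dimension $n$ if and only if $n\le4$. The basic example is explicit: its target is a quotient of $S^3\times S^2$ by a free involution. We also find the exact range in the simply connected case.

\begin{thm}\label{C}
Conjecture~\ref{conj} holds for simply connected manifolds of dimension $\le8$. For every $n\ge9$ there is a degree one map $M\to N$ of simply connected closed $n$-manifolds with
$$\cat M\le\Big\lfloor\frac{n+5}4\Big\rfloor<\Big\lfloor\frac{n-1}2\Big\rfloor\le\cat N.$$
\end{thm}

One might hope to rescue the conjecture by an inequality such as $\cat N\le2\cat M$. Our last theorem shows that there is no such inequality.

\begin{thm}\label{D}
For every $k$ there is a degree one map $M\to N$ of simply connected closed manifolds with $\cat M\le3$ and $\cat N\ge k$.
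\end{thm}

All the counterexamples have the same origin. A degree one map is injective in ordinary cohomology, but it need not be injective in a theory for which $M$ is not orientable. We detect $\cat N$ in stable cohomotopy or in K-theory, and we give $M$ a normal bundle that destroys the obstruction. In the simplest case $w_2$ kills the Hopf element $\eta$. That effect was used by Bolotov and Dranishnikov~\cite{BD} to deform classifying maps of totally non-spin manifolds. The combination of stable cohomotopy with surgery in this subject goes back to~\cite{R1}.

\section{Preliminaries}

In the statements below, manifolds are closed, connected, smooth and oriented unless we say otherwise. A map is \emph{$r$-connected} if its homotopy fiber is $(r-1)$-connected.

\subsection{LS-category}
For a map $f:X\to B$ we write $\cat f\le k$ if $X$ has a cover by $k+1$ open sets on each of which $f$ is null-homotopic. We put $\cat X=\cat(1_X)$. The following facts can be found in~\cite{CLOT}.
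\begin{itemize}
\item $\cat X\le\dim X$ and $\cat(X\times Y)\le\cat X+\cat Y$.
\item Passing to a covering space or to a homotopy retract does not increase the category.
\item If $\cat X<k$, then the reduced diagonal $X\to X^{\wedge k}$ is null-homotopic.
\item The cup-length is a lower bound for $\cat X$, both for local coefficients and for multiplicative cohomology theories.
\end{itemize}

\subsection{Ganea--Schwarz fibrations}
Let $p_k^B:G_k(B)\to B$ be the fiberwise join of $k+1$ copies of the based path fibration $PB\to B$. Its fiber $F_k(B)$ is the join of $k+1$ copies of $\Omega B$. By the Ganea--Schwarz theorem~\cite{CLOT}, $\cat f\le k$ if and only if $f$ lifts to $G_k(B)$.

A join of $(a_i-2)$-connected spaces is $(\sum a_i-2)$-connected. Hence $F_k(B)$ is $(k-1)$-connected, and it is $2k$-connected if $B$ is simply connected.

\subsection{Highly connected maps}
For $B=B\pi_1(X)$, $r=2$ and $s=1$, the next lemma is a theorem of Dranishnikov~\cite{D2}. We follow his method of Kolmogorov--Ostrand multiple covers.

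\begin{lem}\label{compare}
Let $X$ be an $(s-1)$-connected finite simplicial complex of dimension $n$, and let $f:X\to B$ be $r$-connected, where $r\ge s\ge1$. If $\cat f\le c$ and $cs\le n$, then
$$\cat X\le c+\Big\lfloor\frac{n-cs}{r}\Big\rfloor.$$
\end{lem}

\begin{proof}
Denote the right-hand side by $k$ and put $m=k+1-c$. Then $mr+cs\ge n+1$.

Take a partition of unity $g_0,\dots,g_c$ such that $f$ is null-homotopic on each set $\{g_j>0\}$. Put $t_{-1}=0$ and $t_j=g_0+\dots+g_j$. Choose distinct numbers $\theta_0,\dots,\theta_k\in(0,1)$ and define
$$U_i=\bigsqcup_{j=0}^c\{x\mid t_{j-1}(x)<\theta_i<t_j(x)\}.$$
Then $f$ is null-homotopic on $U_i$. A point $x$ misses $U_i$ only if $\theta_i$ is one of the numbers $t_0(x),\dots,t_{c-1}(x)$. So every point lies in at least $m$ of the sets $U_i$. After subdivision the same is true for every closed simplex. Let $Q_i$ be the union of the simplices contained in $U_i$.

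The inclusion $Q_i\to X$ lifts to the homotopy fiber $\Phi$ of $f$. Pulling back the path fibration of $\Phi$, we obtain a fibration $P_i\to Q_i$ with $(r-2)$-connected fiber $\Omega\Phi$. It comes with a fiberwise map $P_i\to PX|_{Q_i}$.

For a simplex $\sigma$, let $E_\sigma\to\sigma$ be the fiberwise join of $k+1$ fibrations: the $i$-th one is $P_i|_\sigma$ if $\sigma\subset Q_i$, and $PX|_\sigma$ otherwise. The fiber of $E_\sigma$ is $(mr+cs-2)$-connected, hence $(n-1)$-connected. For faces $\sigma'\subset\sigma$ there are compatible fiberwise maps $E_{\sigma'}\to E_\sigma\to G_k(X)$.

We construct compatible sections of all the $E_\sigma$ by induction on $\dim\sigma$. The sections already constructed define a section of $E_\sigma$ over $\partial\sigma$, and it extends over $\sigma$ by connectivity. Together these sections give a section of $p_k^X$.
\end{proof}

\subsection{Surgery}
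Let $\xi$ be an oriented stable vector bundle over a connected space $B$ that has the homotopy type of a complex with finite skeleta. A \emph{$(B,\xi)$-manifold} is a compact manifold with a map to $B$ and a stable isomorphism of its normal bundle with the pull-back of $\xi$. The bordism groups of such manifolds are the homotopy groups of the Thom spectrum of $\xi$. We need only surgery below the middle dimension.

\begin{thm}[\cite{Wa}, \cite{Kr}]\label{surgery}
Every $(B,\xi)$-manifold of dimension $n\ge5$ is bordant, relative to its boundary, to one whose map to $B$ is $\lfloor n/2\rfloor$-connected.
\end{thm}

\section{On the category of the product of lens spaces}

We solve the lifting problem for the classifying map separately at different primes. This is in the spirit of \"Ozaydin's work on equivariant maps~\cite{Oz}.

\begin{prop}\label{coprime}
Let $K_1,\dots,K_t$ be connected complexes of dimension $\le n$, $n\ge1$, whose fundamental groups $\Gamma_i$ are finite of pairwise relatively prime orders. Put $\Gamma=\prod\Gamma_i$. Then the classifying map $u:\prod K_i\to B\Gamma$ has $\cat u\le n+1$.
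\end{prop}

\begin{proof}
The fiber $F$ of $E=G_{n+1}(B\Gamma)\to B\Gamma$ is $n$-connected, and in particular simply connected. Partition the set of all primes into sets $\mathcal P_1,\dots,\mathcal P_t$ so that $\mathcal P_i$ contains the prime divisors of $|\Gamma_i|$.

Let $E_i\to B\Gamma$ be the fiberwise localization of $E$ at $\mathcal P_i$, and let $E_0\to B\Gamma$ be the fiberwise rationalization~\cite{BK}. Their fibers $F_i$ are $n$-connected. By the arithmetic square, $E$ is the fiberwise homotopy pull-back of $E_1,\dots,E_t$ over $E_0$. So it suffices to lift $u$ to $E_1,\dots,E_t$ in such a way that all the induced lifts to $E_0$ are vertically homotopic.

The group $\Gamma$ has no cohomology in positive degrees with coefficients in rational vector spaces. Hence $E_0\to B\Gamma$ has a section $s_0$.

The map $u$ factors through $B_i=K_i\times\prod_{j\ne i}B\Gamma_j$. This space has a finite covering that is homotopy equivalent to $K_i$ and whose degree is invertible in $\Z_{(\mathcal P_i)}$. By transfer,
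\begin{equation}\label{van}
H^j(B_i;A)=0\quad\text{for }j>n
\end{equation}
for every local system $A$ of $\Z_{(\mathcal P_i)}$-modules.

The obstructions to lifting $B_i\to B\Gamma$ to $E_i$ lie in $H^{j+1}(B_i;\pi_jF_i)$ with $j>n$. By~\eqref{van} there is a lift $s_i$. The obstructions to a vertical homotopy between $s_0$ and the image of $s_i$ in $E_0$ lie in $H^j(B_i;\pi_jF_0)$ with $j>n$. They vanish by~\eqref{van} as well. Pulling back these lifts and homotopies to $\prod K_i$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
We begin with the standard lower bounds. For a prime $\ell$, the top mod $\ell$ cohomology class of $L^n_\ell$ comes from $B\Z_\ell$. By the universality of the Berstein--Schwarz class $\beta$~\cite{DR}, it is the image of $\beta^n$ under a coefficient homomorphism. Hence the twisted cup-length of $S^m\times L^n_\ell$ is at least $n+1$, and that of $L^m_\ell\times L^n_\ell$ is $m+n$.

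If $\ell$ divides $q$, then a space of the first type covers $X=L^m_p\times L^n_q$. So $\cat X\ge n+1$. If $\ell$ divides both $p$ and $q$, then a space of the second type covers $X$. In that case $\cat X=\dim X=m+n$.

Now let $\gcd(p,q)=1$. The classifying map $u$ of $X$ has homotopy fiber $S^m\times S^n$, so it is $m$-connected. By Proposition~\ref{coprime}, $\cat u\le n+1$. Lemma~\ref{compare} with $s=1$ gives
$$\cat X\le n+1+\Big\lfloor\frac{m-1}m\Big\rfloor=n+1.\qed$$

\begin{rem}
For $t\ge2$ pairwise relatively prime numbers $p_i\ge2$ and odd $n\ge3$, the same argument gives
$$\cat(L^n_{p_1}\times\dots\times L^n_{p_t})=n+t-1.$$
The upper bound is $n+1+\lfloor(tn-n-1)/n\rfloor$, and the lower bound comes from the covering space $L^n_\ell\times(S^n)^{t-1}$.
\end{rem}

\section{Degree one maps that raise the category}

We regard $S^3$ as the group of unit quaternions and $S^2$ as the set of purely imaginary unit quaternions. For $v\in S^2$ we write $e^{\theta v}=\cos\theta+v\sin\theta$. The formula
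$$\tau(g,v)=(g^{-1},-g^{-1}vg)$$
defines an involution of $\tilde N=S^3\times S^2$. It is free, since $g=g^{-1}$ forces $g=\pm1$. It preserves the orientation, since $g\mapsto g^{-1}$ and $v\mapsto-v$ both reverse it. Throughout this section
$$N=(S^3\times S^2)/\tau.$$

\subsection{The domain}

\begin{prop}\label{domain}
There is a degree one map $M\to N$ from a $5$-manifold with $\cat M\le3$.
\end{prop}

\begin{proof}
Let $\lambda:[0,2\pi]\to[0,2\pi]$ be a smooth nondecreasing function that equals $0$ near $0$, equals $\pi$ near $\pi$, and equals $2\pi$ near $2\pi$. Let $\tilde M_0=(\R/2\pi\Z)\times S^2\times S^2$, and define a smooth map $g:\tilde M_0\to S^3$ by
$$
g(\theta,u,v)=\begin{cases}e^{\lambda(\theta)u},&0\le\theta\le\pi,\\ e^{\lambda(\theta)v},&\pi\le\theta\le2\pi.\end{cases}
$$
With $g=g(\theta,u,v)$, put
$$\phi(\theta,u,v)=(g,v),\qquad \tau_0(\theta,u,v)=(\theta,-u,-g^{-1}vg).$$
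For $\theta\ge\pi$ the quaternion $g$ commutes with $v$. Hence $g\circ\tau_0=g^{-1}$ in both ranges of $\theta$. It follows that $\tau_0$ is an involution and that $\phi\tau_0=\tau\phi$. Clearly $\tau_0$ is free and preserves the orientation.

For $\theta\le\pi$ the map $\phi$ is given by polar coordinates on $S^3$. The remaining part of $\tilde M_0$ is mapped into a $3$-dimensional subset. So, for a suitable orientation, $\phi$ induces a degree one map $f_0:M_0=\tilde M_0/\tau_0\to N$.

The coordinate $u$ defines a map $\rho_0:M_0\to\RP^2$ that classifies the double covering $\tilde M_0\to M_0$. The kernel of the epimorphism $\pi_1(M_0)\to\pi_1(\RP^2)$ is generated by an embedded circle $\gamma=(\R/2\pi\Z)\times\{u\}\times\{v\}$. The loop $\rho_0(\gamma)$ is constant. The loop $f_0(\gamma)$ is null-homotopic, because it lifts to a loop in $\tilde N$.

Let $M$ be obtained from $M_0$ by surgery on $\gamma$. Both maps extend over the trace of the surgery. We get a degree one map $M\to N$ and a map $M\to\RP^2$ that induces an isomorphism of fundamental groups. The composition $M\to\RP^2\subset\RP^\infty$ is $2$-connected and has category at most $2$. By Lemma~\ref{compare}, $\cat M\le2+\lfloor3/2\rfloor=3$.
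\end{proof}

\subsection{The target}
Let $\TT^j$ denote the $j$-dimensional torus.

\begin{prop}\label{target}
$\cat(N\times\TT^{n-5})\ge n-1$ for every $n\ge5$.
\end{prop}

\begin{proof}
Put $X=N\times\TT^{n-5}$, and let $t:X\to\TT^{n-5}$ be the projection. Let $L$ be the real line bundle associated with $\tilde N\to N$. Sections of $4L$ are the maps $s:\tilde N\to\R^4$ with $s\tau=-s$.

Let $\xi=4L\oplus\R^{n-5}$. Both $\xi$ and $TX=TN\oplus\R^{n-5}$ are oriented bundles pulled back from $N$. Let $P\to N$ be the bundle of orientation preserving isomorphisms
$$\R^2\oplus\xi_x\to\R\oplus T_xN\oplus\R^{n-5}.$$
Its fiber is $GL^+_{n+1}(\R)$, which has fundamental group $\Z_2$.

\smallskip
\emph{Step 1: $\pi_1(P)\cong\Z_4$.}
Since $\tilde N$ is parallelizable, the pull-back of $P$ to $\tilde N$ is trivial. So there is an exact sequence
$$0\to\Z_2\to\pi_1(P)\to\pi_1(N)=\Z_2\to0.$$
The submanifold $R=(\{1\}\times S^2)/\tau\cong\RP^2$ has normal bundle $3L$, as one sees from the section $\Imag g$ of $3L$. Also $\R\oplus TR\cong3L$. Hence $\R\oplus TN|_R\cong6L$.

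On $R$ we have $w_2(6L)\ne0=w_2(4L)$, so $P$ has no section over $R$. If $\pi_1(P)$ were $\Z_2\times\Z_2$, a section over $\RP^1\subset R$ would have trivial square in $\pi_1(P)$. It would then extend over the $2$-cell of $R$, because the fundamental group of the fiber injects into $\pi_1(P)$. Thus $\pi_1(P)=H_1(P)\cong\Z_4$.

\smallskip
\emph{Step 2: a zero set.}
Fix $v_0\in S^2$ and put
$$s(g,v)=\big(\Imag g,\ (\Real g)\,\langle v+g^{-1}vg,v_0\rangle\big)\in\R^4.$$
Then $s\tau=-s$. The equations $s=0$, $t=1$ transversally define a $1$-manifold $C\subset X$. It consists of two circles $C_\pm$, given by $g=\pm1$ and $v\perp v_0$. Each of them represents the generator of $\pi_1(N)$.

The differential of $(s,t)$ identifies the normal bundle of $C$ with $\xi$. Orient $C$ so that the resulting isomorphism $\R\oplus\xi\cong TC\oplus\xi\cong TX|_C$ preserves orientations. Adding the identity of $\R$, we obtain loops $c_\pm$ in $P$ that cover $C_\pm$. Their classes are generators of $\Z_4$.

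We claim that $[c_+]=[c_-]$. Consider the flow
$$\psi_\theta(g,v)=(e^{\theta v}g,v)$$
on $\tilde N$. It commutes with $\tau$, since both compositions send $(g,v)$ to $(g^{-1}e^{-\theta v},-g^{-1}vg)$. Identify $\R^4$ with $\C^2$. Then $(x,y)\mapsto(\psi_\theta x,e^{i\theta}y)$ defines a flow on $4L$. Together with $d\psi_\theta$ it gives a flow on $P$.

We have $\psi_\pi(g,v)=(-g,v)$ and $s\psi_\pi=-s$. So at time $\pi$ the flow preserves the section $s$ and carries $C_+$ to $C_-$. This proves the claim. Consequently
\begin{equation}\label{two}
[c_+]+[c_-]\ne0\quad\text{in }H_1(P).
\end{equation}

\smallskip
\emph{Step 3.}
Suppose that $\cat X\le n-2$. Then $X$ is covered by closed sets $A_1,\dots,A_{n-1}$ that have neighborhoods contractible in $X$. For $i\le4$ choose a section $s_i'$ of $L$ over $X$ with no zeros on $A_i$. For $j\le n-5$ deform the $j$-th coordinate of $t$ to a map $t_j':X\to S^1$ that omits the value $1$ on $A_{4+j}$. The equations $s'=0$, $t'=1$ have no solutions.

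A generic homotopy from $(s,t)$ to $(s',t')$ yields a compact surface $\Sigma\subset X\times[0,1]$ with $\partial\Sigma=C\times\{0\}$. It comes with an isomorphism
$$T\Sigma\oplus\xi\cong\R\oplus TX|_\Sigma$$
that extends the one over $C$. In particular $\Sigma$ is oriented. Discard its closed components and choose an oriented trivialization of $T\Sigma$. This gives a map $\Sigma\to P$.

Along $\partial\Sigma$, the chosen trivialization differs from the frame (inward normal, tangent) by loops in $GL_2^+(\R)$ of total degree $\pm\chi(\Sigma)$. This number is even, because $\partial\Sigma$ has two components. Therefore $[c_+]+[c_-]=0$ in $H_1(P)$, which contradicts~\eqref{two}.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Multiply the map of Proposition~\ref{domain} by the identity of $\TT^{n-5}$. The domain has category at most $3+(n-5)=n-2$. The target has category at least $n-1$ by Proposition~\ref{target}.\qed

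\begin{rem}
For $n=5$ the proof shows that there is no equivariant map $\tilde N\to S^3$ with the antipodal action on $S^3$. Obstructions of this kind, invisible in ordinary cohomology, occur in Stolz's computation of the level of projective spaces~\cite{St}.

Note also that $\dim N\le2\cat N-3$. So normality cannot be omitted from the theorem of Dranishnikov and Scott~\cite{DSc}.
\end{rem}

\section{On the category of simply connected manifolds}

\subsection{Dimensions $n\ge9$}
We prove the second statement of Theorem~\ref{C}. Put
$$q=\lfloor n/2\rfloor,\qquad k=\lfloor(n-1)/2\rfloor,\qquad c=\lfloor(n+5)/4\rfloor.$$
Then $c<k$. Let $Y=(S^2)^k$ for odd $n$, and $Y=(S^2)^{k-1}\times S^3$ for even $n$. Thus $\dim Y=n-1$.

Frame $Y\times S^1$ using the Lie framing on the circle. By Theorem~\ref{surgery}, the projection $Y\times S^1\to Y$ is framed bordant to a $q$-connected map $h:N\to Y$. In particular $N$ is simply connected.

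The projections of $Y$ onto its factors define reduced stable cohomotopy classes $x_1,\dots,x_k$. The value of $x_1\cdots x_k$ on a framed $n$-manifold over $Y$ is the framed bordism class of the preimage of a regular value. On $Y\times S^1$, and hence on $N$, this value is $\eta\ne0$. Therefore $h^*x_1\cdots h^*x_k\ne0$ and $\cat N\ge k$.

Now regard $N$ as a manifold over $N\times BSO$, equipped with the universal bundle from the second factor. By Theorem~\ref{surgery} it is bordant to a manifold $M$ with a $q$-connected map $M\to N\times BSO$. Then $M$ is simply connected, and the projection $M\to N$ has degree one. The composition $g:M\to B=Y\times BSO$ is also $q$-connected.

Bordism over $B$ is oriented bordism over $Y$, and there $Y\times S^1$ bounds $Y\times D^2$. So $M=\partial W$, and $g$ extends to a map $G:W\to B$. By Theorem~\ref{surgery} we may take $G$ to be $q$-connected. Then the pair $(W,M)$ is $(q-1)$-connected. By Poincar\'e duality,
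$$H^j(W;A)\cong H_{n+1-j}(W,M;A)=0\quad\text{for }j>n+1-q$$
and all abelian groups $A$.

We have $4c\ge n+2$, so $2c+2>n+1-q$. Since $F_c(B)$ is $2c$-connected, all the obstructions to lifting $G$ to $G_c(B)$ vanish. Hence $\cat g\le c$. Finally, $n-2c\le n/2-1<q$, and Lemma~\ref{compare} with $s=2$ gives $\cat M\le c$.\qed

\subsection{The stable Euler class}
We work in the homotopy category of spectra over a pointed connected space $X$~\cite{MS}. Let $S_X$ be the constant sphere spectrum. For a map $f$, let $f_!$ be the left adjoint of the pull-back $f^*$.

The inclusion of a base point is always denoted by $i$. For a spectrum $W$, the fiber of $i_!W$ is $W\wedge\Omega X_+$. Define $I_X$ and $e=e_X$ by the cofiber sequence
$$i_!S\to S_X\xrightarrow{\ e\ }I_X.$$
The fiber of $I_X$ is $\Sigma^\infty\Sigma\Omega X$, which is $1$-connected when $X$ is simply connected. By the projection formula, every spectrum $A$ over $X$ fits into a natural cofiber sequence
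\begin{equation}\label{cof}
i_!i^*A\to A\xrightarrow{1\wedge e}A\wedge I_X .
\end{equation}
If $A=i_!W$, the first map has a right inverse, so the second map is zero.

The power $e^{k+1}:S_X\to I_X^{\wedge(k+1)}$ is the stable cohomotopy Euler class of the fibration $p_k^X$. It vanishes if $\cat X\le k$. Conversely, a fibration with $r$-connected fiber over a complex of dimension $\le2r+1$ has a section if its stable Euler class vanishes~\cite{KW}. Since $F_2(X)$ is $4$-connected for simply connected $X$, we get:
\begin{equation}\label{stable}
\text{if $\pi_1(X)=0$, $\dim X\le9$ and $e_X^3=0$, then $\cat X\le2$.}
\end{equation}

\begin{prop}\label{cat2}
Let $f:M\to N$ be a degree one map of simply connected $n$-manifolds, $n\ge5$. If $\cat M\le2$, then $e_N^3=0$.
\end{prop}

\begin{proof}
By Hopf's theorem~\cite{Ep} we may assume that the preimage of a disk $D_N\subset N$ is a disk $D_M$ which is mapped onto it diffeomorphically. Let $M_0$ and $N_0$ be the closures of the complements of these disks. We choose the base points on the boundary spheres. We also write $f$ for the restriction $M_0\to N_0$.

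\smallskip
\emph{Step 1: $e_{M_0}^2=0$.}
Since $e_M^3=0$, the sequence~\eqref{cof} shows that $e_M^2$ factors through a spectrum of the form $A=i_!W$. Let $j:M_0\to M$ be the inclusion.

Poincar\'e duality identifies the restriction $[S_M,A]\to[S_{M_0},j^*A]$ with the map from the homology of $M$ to the homology of $(M,D_M)$, both with coefficients in $A\wedge S^{-TM}$. For $A=i_!W$ every homology class of $M$ is carried by the base point, which lies in $D_M$. So the restriction is zero, and $j^*e_M^2=0$.

The map $j$ is $(n-1)$-connected. Hence $I_{M_0}^{\wedge2}\to j^*I_M^{\wedge2}$ is $(n+1)$-connected on fibers. As $\dim M_0=n$, it follows that $e_{M_0}^2=0$.

\smallskip
\emph{Step 2: transfer to $N_0$.}
Let $W=i^*I_{M_0}$. By Step 1 and~\eqref{cof}, the class $e_{M_0}$ factors as
$$S_{M_0}\xrightarrow{\ \epsilon\ }i_!W\xrightarrow{\ \kappa\ }I_{M_0}.$$
Let $\gamma=f^*TN_0-TM_0$, and let $t:S_{N_0}\to f_!S^\gamma$ be the Pontryagin--Thom map of $f$. After smashing with $H\Z$, the orientation of $\gamma$ gives a Thom equivalence $S^\gamma\simeq S_{M_0}$. The composition
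$$S_{N_0}\xrightarrow{\ t\ }f_!S^\gamma\simeq f_!S_{M_0}\to S_{N_0}$$
then becomes multiplication by $\deg f=1$.

The key point is that $i_!W$ absorbs the twist before smashing with $H\Z$. Indeed, the projection formula and an oriented trivialization of $\gamma$ at the base point give
$$i_!W\wedge S^\gamma\simeq i_!(W\wedge i^*S^\gamma)\simeq i_!W .$$
After smashing with $H\Z$ this agrees with the Thom equivalence. Define
\begin{align*}
\epsilon'&:S_{N_0}\xrightarrow{\ t\ }f_!S^\gamma\xrightarrow{f_!(\epsilon\wedge1)}f_!(i_!W\wedge S^\gamma)\simeq f_!i_!W=i_!W,\\
\kappa'&:i_!W=f_!i_!W\xrightarrow{f_!\kappa}f_!I_{M_0}\to I_{N_0}.
\end{align*}
By the above and the naturality of $e$, the maps $\kappa'\epsilon'$ and $e_{N_0}$ agree after smashing with $H\Z$.

\smallskip
\emph{Step 3: $e_{N_0}^2=0$.}
Write $I=I_{N_0}$ and $e=e_{N_0}$. The fibers of $i_!W$ and $I$ are $1$-connected. So $[i_!S,i_!W]=0$, and therefore $\epsilon'=\mu e$ for some $\mu:I\to i_!W$.

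By Step 2, $(\kappa'\mu-1)e$ vanishes after smashing with $H\Z$. Since $[\Sigma i_!S,H\Z\wedge I]=H_1(i^*I)=0$, the map $\kappa'\mu-1$ also vanishes after smashing with $H\Z$. Thus $\kappa'\mu$ is a homology equivalence on fibers, and hence an equivalence.

So $I$ is a retract of $i_!W$. The natural map $1\wedge e$ in~\eqref{cof} vanishes for $A=i_!W$, and therefore also for $A=I$. This gives $e^2=0$.

\smallskip
We conclude that $e_N^2$ restricts to zero on $N_0$. The class $e_N$ restricts to zero on $D_N$. Since $N=N_0\cup D_N$, the product $e_N^3$ is zero.
\end{proof}

\subsection{Dimensions $n\le8$}
We complete the proof of Theorem~\ref{C}. Let $f:M\to N$ be a degree one map of simply connected $n$-manifolds with $n\le8$. Then $\cat N\le n/2\le4$, and $f^*$ is injective in cohomology.

If $\cat M=1$, then $M$ is a homology sphere by Poincar\'e duality. So $N$ is a homotopy sphere and $\cat N=1$.

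Let $\cat M=2$. For $n\le5$ there is nothing to prove. For $n\ge6$ we have $\cat N\le2$ by Proposition~\ref{cat2} and~\eqref{stable}.

The remaining case, $\cat M=3$ and $n=8$, is treated in~\cite{DK} as follows. The only obstruction to a section of $p_3^N$ lies in $H^8(N;\pi_7F_3(N))$. It is killed by $f^*$, because $\cat f\le3$. So it is zero, and $\cat N\le3$.\qed

\section{On degree one images of manifolds of category three}

To prove Theorem~\ref{D} we construct a finite complex of large category that behaves like a suspension with respect to a certain Thom spectrum $T$. Then we pass to manifolds by surgery.

\subsection{A K-acyclic Thom spectrum}
Let $Z=S^1\wedge\RP^\infty$. Let $\xi$ be the stable bundle $(\mu-1)\otimes(L-1)$ over $Z$, where $\mu$ and $L$ are the nontrivial real line bundles over $S^1$ and $\RP^\infty$. With $a=w_1(\mu)$ and $x=w_1(L)$ we have
$$w(\xi)=\frac{1+a+x}{(1+a)(1+x)}=1+\sum_{j\ge1}ax^j.$$
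In particular $\xi$ is orientable. Let $T$ be its Thom spectrum, with Thom class $U$ in degree $0$. We call the inclusion $S\to T$ of the bottom cell the \emph{unit}. (The spectrum $T$ is the cofiber of a Kahn--Priddy map, but we do not need this.)

Let $P_0$ be a mod $2$ Moore space of dimension so large that the Adams map $v:\Sigma^8P_0\to P_0$ exists as a map of spaces~\cite{Ad}. It induces an isomorphism in K-theory. Put $P_i=\Sigma^{8i}P_0$, and write $v^d:P_{i+d}\to P_i$ for the iterates of $v$.

We use the following theorem of Bousfield~\cite[\S4]{Bo}, which rests on work of Mahowald~\cite{Ma}: \emph{if $Y$ is a spectrum with $K_*(Y;\Z_2)=0$, then for every stable map $g:P_i\to Y$ the composition $gv^d$ is null-homotopic for large $d$.}

\begin{lem}\label{kill}
For every spectrum $Y$ and every stable map $g:P_i\to Y\wedge T$, the composition $gv^d$ is null-homotopic for large $d$.
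\end{lem}

\begin{proof}
The classes $U$ and $ax^jU$, $j\ge1$, form a basis of $H^*(T;\Z_2)$. The Milnor derivation $Q_1=Sq^3+Sq^2Sq^1$ acts on them by
$$Q_1U=w_3(\xi)U=ax^2U,\qquad Q_1(ax^jU)=j\,ax^{j+3}U.$$
So the kernel and the image of $Q_1$ are both spanned by the classes $ax^jU$ with $j$ even.

The differential $d^3$ in the Atiyah--Hirzebruch spectral sequence for mod $2$ K-homology is dual to $Q_1$. Hence $K_*(T;\Z_2)=0$. It follows that $K_*(Y\wedge T;\Z_2)=0$, and the quoted theorem applies.
\end{proof}

\subsection{Hopf invariants}
We combine the Hopf invariants of Berstein--Hilton and Iwase~\cite{BH}, \cite{Iw} with a fiberwise construction of the kind studied in~\cite{SST}.

For a space $F$, let $R(F)$ be the homotopy fiber of $\Omega^\infty(F_+\wedge T)\to\Omega^\infty T$ over the unit. There is a natural map $F\to R(F)$. If $F$ is pointed, then $R(F)\simeq\Omega^\infty(F\wedge T)$.

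For a simply connected pointed complex $X$, let $E_X\to X$ be the mapping path fibration of the evaluation map $\Sigma\Omega X\to X$. Denote its fiber by $F_X$. Applying $R$ fiberwise, we obtain a fibration $R_X\to X$ and a fiberwise map $E_X\to R_X$, both natural in $X$.

We say that $X$ is \emph{$T$-split} if $R_X\to X$ has a section. This property is homotopy invariant. For a suspension, the evaluation map has the canonical section $\Sigma D\to\Sigma\Omega\Sigma D$, which is natural in $D$. So every pointed map $\alpha:\Sigma D\to X$ has a \emph{canonical lift} to $E_X$, and hence to $R_X$. In particular, simply connected suspensions are $T$-split.

\begin{lem}\label{hopf}
Let $X$ be $T$-split, and let $\alpha:\Sigma D'\to X$ be a pointed map with $D'$ connected. There is a stable map $H:\Sigma D'\to F_X\wedge T$ with the following property. If $D$ is connected, $\phi:D\to D'$ is a pointed map, and $H\circ\Sigma\phi$ is null-homotopic, then the mapping cone $X'$ of $\alpha\circ\Sigma\phi$ is $T$-split.
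\end{lem}

\begin{proof}
The fiber $R(F_X)$ is connected, so there is a pointed section $s$ of $R_X$. The cofibration $D'\to CD'\to\Sigma D'$ identifies the vertical homotopy classes of pointed lifts of $\alpha$ to $R_X$ with
$$[\Sigma D',R(F_X)]=[\Sigma^\infty\Sigma D',F_X\wedge T].$$
Here the canonical lift corresponds to zero, and the identification is natural with respect to suspension maps. Let $H$ be the element that corresponds to $s\alpha$.

If $H\circ\Sigma\phi=0$, then $s\circ\alpha\circ\Sigma\phi$ is vertically homotopic to the canonical lift of $\alpha\circ\Sigma\phi$. The cone on $\Sigma D$ is the suspension $\Sigma CD$. So this canonical lift extends to the canonical lift of the characteristic map $\Sigma CD\to X'$ to $R_{X'}$. By homotopy extension, $s$ extends to a section of $R_{X'}$.
\end{proof}

\begin{prop}\label{complex}
For every $k$ there is a finite simply connected $T$-split complex $X$ with $\cat X\ge k$.
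\end{prop}

\begin{proof}
For a pointed space $A$, let $W_j(A)\subset A^k$ consist of the points that have at most $j$ coordinates different from the base point. Thus $W_1(A)$ is a wedge and $W_k(A)=A^k$. For $j\ge2$ the space $W_j(\Sigma P)$ is the mapping cone of the higher Whitehead product map
$$\omega_j:\bigvee_{\binom kj}\Sigma^{j-1}P^{\wedge j}\to W_{j-1}(\Sigma P),$$
and this description is natural in $P$~\cite{Po}.

We choose integers $0=i_1<i_2<\dots<i_k$ inductively and put $A_j=\Sigma P_{i_j}$. Along with them we construct $T$-split complexes $X_j$ and maps
$$W_j(A_j)\to X_j\to A_1^k$$
whose composition is induced by $v^{i_j}$. We start with the suspension $X_1=W_1(A_1)$.

Given $X_{j-1}$, put $P=P_{i_{j-1}}$ and $i_j=i_{j-1}+d$, where $d$ is to be specified. Let $X_j$ be obtained by attaching $W_j(A_j)$ to $X_{j-1}$ along the map
$$W_{j-1}(A_j)\xrightarrow{\ v^d\ }W_{j-1}(A_{j-1})\to X_{j-1}.$$
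The maps to $A_1^k$ agree on $W_{j-1}(A_j)$, so they define a map $X_j\to A_1^k$.

By naturality, $X_j$ is homotopy equivalent to the mapping cone of $\alpha\circ\Sigma\phi$, where
$$\alpha:\Sigma D'=\bigvee\Sigma^{j-1}P^{\wedge j}\xrightarrow{\ \omega_j\ }W_{j-1}(A_{j-1})\to X_{j-1},\qquad \Sigma\phi=\bigvee\Sigma^{j-1}(v^d)^{\wedge j}.$$
The map $\alpha$ does not depend on $d$. Let $H$ be the stable map associated with it by Lemma~\ref{hopf}.

Write $\Sigma D'=P\wedge C$ with $C$ a finite complex. Then $\Sigma\phi$ factors through $v^d\wedge1_C$. The map $H$ is adjoint to a stable map $P\to C^*\wedge F_{X_{j-1}}\wedge T$, where $C^*$ is the Spanier--Whitehead dual of $C$. By Lemma~\ref{kill} we can choose $d$ so large that $H\circ\Sigma\phi=0$. Then $X_j$ is $T$-split.

Let $X=X_k$. The coordinates of $X\to A_1^k$ define a map $X^{\wedge k}\to A_1^{\wedge k}$. The composition
$$A_k^k\to X\to X^{\wedge k}\to A_1^{\wedge k},$$
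with the reduced diagonal in the middle, equals the collapse $A_k^k\to A_k^{\wedge k}$ followed by the K-equivalence $(\Sigma v^{i_k})^{\wedge k}$. The collapse is stably split, so the composition is surjective in reduced mod $2$ K-homology. For $A_1^{\wedge k}$ this homology is nonzero by the K\"unneth formula. Hence the reduced diagonal of $X$ is essential, and $\cat X\ge k$.
\end{proof}

\subsection{Proof of Theorem~\ref{D}}
Take $X$ from Proposition~\ref{complex}, realized as a finite polyhedron. Let $n\ge2\dim X+2$ and $q=\lfloor n/2\rfloor$. Let $V$ be a smooth regular neighborhood of $X$ in $\R^n$, and let $N$ be the boundary of $V\times[0,1]$ with the corners smoothed.

Then $N$ is stably parallelizable. The projection $\rho:N\to V\simeq X$ is $q$-connected by general position, and it has a homotopy section. So $N$ is simply connected and $\cat N\ge\cat X\ge k$.

Let $p:E\to N$ be the pull-back of $E_X$ by $\rho$. The map $E\to E_X$ is $q$-connected. The space $E$ is simply connected and has finitely generated homology groups, so it has the homotopy type of a complex with finite skeleta.

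Pull back a section of $R_X$ to $N$, and include the fibers of $E$ into the total space. This gives a stable map
$$t:\Sigma^\infty N_+\to E_+\wedge T$$
whose composition with $p_+\wedge1$ is the identity of $N_+$ smashed with the unit.

Let $[N]\in\pi_n^s(N_+)$ be the framed fundamental class. The group $\pi_n(E_+\wedge T)$ is the bordism group of $(E\times Z,\xi)$-manifolds. By Theorem~\ref{surgery} we can represent $t_*[N]$ by a manifold $M$ with a $q$-connected map $M\to E\times Z$. In particular $M$ is simply connected.

Let $f$ be the composition $M\to E\to N$. The class of $M$ in $\pi_n(N_+\wedge T)$ is the image of $[N]$ under the unit. Applying the Thom class $T\to H\Z$, we see that $\deg f=1$.

The composition $M\to E\times Z\to E_X\times Z$ is $q$-connected. Its target is homotopy equivalent to a product of two suspensions, so it has category at most $2$. Lemma~\ref{compare} with $c=s=2$ gives
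$$\cat M\le2+\Big\lfloor\frac{n-4}q\Big\rfloor\le3.\qed$$

\medskip
We do not know whether the number $3$ in Theorem~\ref{D} can be lowered to $2$. By Proposition~\ref{cat2}, a simply connected example with $\cat M=2$ could not be detected by the stable Euler class. Our constructions also depend on the normal bundle of $M$ being different from the pull-back of the normal bundle of $N$. So the following cases remain open.

\begin{question}
Does Conjecture~\ref{conj} hold when $\cat M=2$? Does it hold for all normal maps of degree one?
\end{question}

\end{document}
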